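\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Og}{\mathcal{O}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\As}{\mathbf{A}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Ga}{\mathbf{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\sep}{^{\mathrm{sep}}}
\newcommand{\sh}{^{\mathrm{sh}}}
\newcommand{\Car}{\mathscr{C}}

\title{On rational curves in algebraic groups and the existence of Néron models}
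\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a smooth connected commutative algebraic group $G$ to admit a Néron lft-model over an excellent Dedekind scheme of positive characteristic, with no restriction on the residue fields. It replaces Conjecture I of Bosch-Lütkebohmert-Raynaud, which is known to be false. Over an algebraic curve, the condition says that the rational curves on $G$ are rigid or, equivalently, that $\Hom(H,G)$ is finitely generated over the separable closure for every unirational group $H$. We deduce that Picard varieties of geometrically reduced seminormal proper schemes of any dimension admit Néron lft-models, extending Overkamp's theorem on Jacobians. Finally, we show that Conjecture I fails for the Jacobian of a regular curve whenever the base is an algebraic curve over an imperfect field.
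\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
Let $S$ be an excellent Dedekind scheme whose function field $K$ has characteristic $p>0$, and let $G$ be a smooth connected commutative algebraic group over $K$. This article determines when $G$ admits a Néron lft-model over $S$. A necessary condition is that $G$ be \emph{wound}, i.e., that it contain no copy of $\Ga$. The condition is sufficient if $S$ is local, and Conjecture I of \cite{BLR}, Chapter 10.3 predicted that it is sufficient in general.

Liu and Tong \cite{LT} proved the conjecture for groups of dimension one. Overkamp (\cite{Ov1}, Theorem 1.3) proved it for Jacobians of proper \emph{geometrically reduced} curves and asked whether that hypothesis can be removed (\emph{op. cit.}, Section 4.4). Afterwards, Overkamp and Suzuki \cite{OS} established the conjecture for all $G$ when the residue fields of $S$ are perfect. They also disproved it for imperfect residue fields, by means of the group of logarithmic differential forms of top degree. A second proof and further counterexamples were given in \cite{Ov2}. Thus, for imperfect residue fields, there are families of groups with Néron lft-models and families without them, but the general existence problem is described as open in \cite{Ov2}.

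We shall see that the answer is governed by the rational curves on $G$. For an extension $k$ of $K$ and a dense open subset $U\subseteq\Ps^1_k$, put
$$M_G(U):=G(U_{k\sep})/G(k\sep).$$
This is the group of morphisms $U\to G$ defined over $k\sep$, up to translation. We call $G$ \emph{rigid} if $M_G(U)$ is finitely generated for every dense open $U\subseteq\Ps^1_K$. Semiabelian varieties are rigid, and $\Ga$ is not.

\begin{theorem}[Theorem \ref{curvethm}]\label{A}
Consider the following conditions:\\
(a) $G$ admits a Néron lft-model over $S$,\\
(b) $G$ is rigid,\\
(c) $\Hom(H,G_{K\sep})$ is finitely generated for every unirational algebraic group $H$ over $K\sep$.\\
Then (b) and (c) are equivalent, and they imply (a). If $S$ is of finite type over a field, all three are equivalent.
\end{theorem}

For general $S$, even with infinitely many closed points, the answer cannot depend on $G$ and $K$ alone (see the Remark at the end of Section 3). The following two notions separate the contribution of $G$ from that of $S$.

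\begin{definition}
(i) A \emph{moving pole} of $G$ is a closed point $x\in\Ps^1_k$, for some finitely generated separable extension $k$ of $K$, such that $M_G(\Ps^1_k\setminus\{x\})$ is not finitely generated.\\
(ii) A finitely generated extension $\ell$ of $K$ is \emph{residually separable} over $S$ if every integral $S$-scheme of finite type with function field $\ell$ has a $\kappa(s)\sep$-point above some closed point $s\in S$.
\end{definition}

Our main result, from which Theorem \ref{A} is deduced, is

\begin{theorem}[Theorem \ref{mainthm}]\label{B}
The group $G$ admits a Néron lft-model over $S$ if and only if it is wound and has no moving pole $x$ such that $\kappa(x)$ is residually separable over $S$.
\end{theorem}

We then return to Picard schemes. The Jacobian of a proper geometrically reduced curve is wound exactly if the curve is seminormal (\cite{Ov1}, Section 2.6). Hence Theorem 1.3 of \cite{Ov1} is contained in the one-dimensional case of

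\begin{theorem}[Theorem \ref{picthm}]\label{C}
Let $X$ be a proper seminormal $K$-scheme, each connected component of which has a $K\sep$-point; the last condition holds if $X$ is geometrically reduced. Then every smooth connected subgroup of $\Pic_{X/K}$ admits a Néron lft-model over $S$.
\end{theorem}

The hypothesis on points cannot be dropped, so Overkamp's question has a negative answer, even for regular curves:

\begin{theorem}[Theorem \ref{counterthm}]\label{D}
If $[K:K^p]>p$, there is a regular proper curve $C$ over $K$ whose Jacobian is wound but not rigid. Consequently, if $S$ is of finite type over a field $k_0$, Conjecture I holds for the Jacobians of all regular proper curves over $K$ if and only if $k_0$ is perfect.
\end{theorem}

The ``if'' in the last sentence is the theorem of Overkamp and Suzuki, which we do not reprove.

To prove Theorem \ref{B}, we combine infinitely many bad closed points of $S$ into one complete discrete valuation ring which \emph{contains} $K$. This ring is a cataproduct in the sense of Schoutens \cite{Sch}. Excellence of $S$ makes it geometrically regular over $K$, so Popescu's theorem moves the obstruction to a divisor on a smooth $K$-variety. A trace argument, of a kind familiar from the theory of presheaves with transfers, then moves it to a point of a projective line.

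Several other ideas come from earlier work. The relation between poles of rational maps, generalised Jacobians and unirational subgroups goes back to \cite{BLR}, Chapter 10.3. That non-discrete groups of residues obstruct Néron lft-models is the mechanism behind the counterexamples of \cite{OS} and \cite{Ov2}, and our curve $C$ is built from the equation of the group used in \cite{OS}. Spaces of morphisms from rational curves to wound groups were studied by Rosengarten \cite{Ro1,Ro2}, who uses the word rigidity for a different property.

\subsection{Notation and conventions}
\begin{itemize}
\item All schemes have characteristic $p>0$. Dedekind schemes are connected and of dimension one. The symbols $S$, $K$, $G$ keep their meaning throughout, except that $K$ is an arbitrary field in statements not involving $S$.
\item An \emph{algebraic group} is smooth, connected and commutative. Being wound is insensitive to separable field extensions (\cite{CGP}, Corollary B.3.5 and \cite{BLR}, Chapter 10.3, Remark 4). Separable extensions need not be algebraic.
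\item A \emph{model} of an algebraic group is a smooth separated group scheme of finite type with connected fibres which extends it. A \emph{Néron lft-model} is a smooth separated extension with the Néron mapping property; it need not be of finite type or have connected fibres.
\item We write $\Omega_R$ for the module of absolute differentials of a ring $R$, and $V\sh$ for a strict Henselisation of a local ring $V$.
\end{itemize}
We shall use the following results.
\begin{itemize}
\item[(F1)] An algebraic group admits a Néron lft-model over an excellent discrete valuation ring if and only if it is wound. This model commutes with strict Henselisation, and its geometric component group is finitely generated (\cite{BLR}, Chapter 10.2, Theorem 2 and Chapter 10.1, Proposition 3; \cite{HN}, Proposition 3.5).
\item[(F2)] Let $G$ be wound, with a model $\mathscr G$ over a dense open subset of $S$. Then $G$ admits a Néron lft-model over $S$ if and only if, for almost all closed points $s$, $\mathscr G_{\Og_{S,s}}$ is the identity component of the Néron lft-model over $\Og_{S,s}$ (\cite{BLR}, Chapter 10.1, Proposition 9).
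\item[(F3)] An algebraic group containing neither $\Ga$ nor $\Gm$ has a compactification without rational points in the boundary (\cite{BLR}, Chapter 10.2, Theorem 7).
\item[(F4)] (Weil) A rational map from a smooth variety to an algebraic group which is defined in codimension one is a morphism (\cite{BLR}, Chapter 4.4, Theorem 1).
\item[(F5)] A regular local $K$-algebra $B$ with residue field $\lambda$ is geometrically regular if and only if $\Omega_K\otimes_K\lambda\to\Omega_B\otimes_B\lambda$ is injective. In that case it is a filtered colimit of smooth $K$-algebras, by Popescu's theorem (\cite{Stacks}, Tags 07E5 and 07GC).
\item[(F6)] A finite locally free morphism $\varphi\colon Y'\to Y$ of $K$-schemes induces a trace $\mathrm{Tr}_\varphi\colon G(Y')\to G(Y)$. It commutes with base change, is additive for disjoint unions, and is inverse to $\varphi^\ast$ in degree one (\cite{SGA4}, Exposé XVII, 6.3).
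\end{itemize}

\section{Rational curves on algebraic groups over general fields}
\subsection{Saturated models}
Let $V$ be a discrete valuation ring with field of fractions $F$, and let $\mathscr G$ be a model over $V$ of an algebraic group over $F$. Put
$$\Phi_{\mathscr G}(V):=\mathscr G(\Frac V\sh)/\mathscr G(V\sh).$$
We call $\mathscr G$ \emph{saturated} over $V$ if this group is finitely generated. This depends only on the base change to $V\sh$. If $V$ is a $K$-algebra, we apply these terms to $G$ by using the constant model $G_V$.

A \emph{test family} is a triple $(X,e,f)$, where $X$ is a smooth $V$-scheme of finite type with geometrically connected fibres, $e\in X(V)$, and $f\colon X_F\to\mathscr G_F$ is a morphism with $f(e)=0$. We say that it \emph{extends} if $f$ extends to a morphism $X\to\mathscr G$.

\begin{lemma}\label{satlem}
Suppose that $\mathscr G_F$ admits a Néron lft-model $\mathscr N$ over $V$. The following are equivalent:\\
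(i) the canonical morphism $\mathscr G\to\mathscr N^0$ is an isomorphism,\\
(ii) every test family extends,\\
(iii) $\mathscr G$ is saturated.
\end{lemma}
\begin{proof}
Every test family extends to a morphism $X\to\mathscr N$, which factors through $\mathscr N^0$ by connectedness. Hence (i) implies (ii). Conversely, (ii) applied to $X=\mathscr N^0$ gives an inverse of $\mathscr G\to\mathscr N^0$.

For the remaining implications we may assume $V=V\sh$. Let $\lambda$ be the residue field. If (i) holds, then $\Phi_{\mathscr G}(V)$ is the component group, so (iii) follows from (F1).

Assume (iii), and let $Q$ be the quotient of $\mathscr N^0_\lambda$ by the image of $\mathscr G_\lambda$. This image is smooth, so $\mathscr N^0(V)\to Q(\lambda)$ is surjective. The map kills $\mathscr G(V)$, so $Q(\lambda)$ is finitely generated. The prime-to-$p$ torsion of $Q$ is $\lambda$-rational, hence finite, and therefore $Q$ is unipotent. Now $Q(\lambda)$ is finite and dense, so $Q=0$. Thus $\mathscr G\to\mathscr N^0$ is surjective, birational, separated and quasi-finite. It is an isomorphism by Zariski's Main Theorem.
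\end{proof}

The maximal torus of $G_{\overline K}$ is the closure of its prime-to-$p$ torsion points, which form a Galois-stable subset of $G(K\sep)$. It therefore descends to a torus $T\subseteq G$.

\begin{lemma}\label{toruslem}
Put $G':=G/T$.\\
(i) The group $G'$ contains no non-zero torus, and it is wound if $G$ is.\\
(ii) For a dense open $U\subseteq\Ps^1_k$, the group $M_G(U)$ is finitely generated if and only if $M_{G'}(U)$ is finite.\\
(iii) Let $0\to\mathscr T\to\mathscr G\to\mathscr G'\to0$ be an exact sequence of models over a discrete valuation ring $V$, where $\mathscr T$ is a torus. Then $\mathscr G$ is saturated if and only if $\mathscr G'$ is.
\end{lemma}
\begin{proof}
Extensions of tori are tori, and commutative extensions of $\Ga$ by tori split (\cite{SGA3}, Exposé XVII, Théorème 6.1.1). This gives (i).

For (ii), use the exact sequence
$$0\to M_T(U)\to M_G(U)\to M_{G'}(U)\to\Pic(U_{k\sep})^{\dim T},$$
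whose outer terms are finitely generated. Geometrically, $G'$ is an extension of an Abelian variety by a unipotent group, and every rational curve through the origin lies in the latter. So $M_{G'}(U)$ is killed by a power of $p$, which proves (ii).

Finally, $\mathscr T$ splits over $V\sh$. By Hilbert's Theorem 90, $\Phi_{\mathscr G}(V)$ is therefore an extension of $\Phi_{\mathscr G'}(V)$ by a lattice.
\end{proof}

\begin{lemma}\label{vallem}
Suppose that $G$ is wound and $T=0$. Let $W\supseteq K\sep$ be a valuation ring, of any rank, whose residue field is separable over $K$. Then $G(W)=G(\Frac W)$.
\end{lemma}
\begin{proof}
Let $\overline G$ be a compactification of $G_{K\sep}$ as in (F3). No boundary point has a residue field separable over $K\sep$, since its closure would contain a rational point. A point of $G(\Frac W)$ extends to a morphism $\Spec W\to\overline G$. This morphism must send the closed point, and hence all of $\Spec W$, into $G$.
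\end{proof}

\subsection{Critical divisors}
In this subsection, $G$ is wound. A prime divisor $D$ on a smooth integral $K$-scheme $Y$ will be called \emph{critical} if $G$ is not saturated over $\Og_{Y,D}$. We use the same word for closed points of $\Ps^1_k$ with $k$ finitely generated and separable over $K$, since their local rings are of this form.

\begin{proposition}\label{lineprop}
Let $k$ be a finitely generated separable extension of $K$.\\
(i) If the complement of a dense open $U\subseteq\Ps^1_k$ contains no critical point, then $M_G(U)$ is finitely generated.\\
(ii) A closed point $x\in\Ps^1_k$ is critical if and only if it is a moving pole.
\end{proposition}
\begin{proof}
Morphisms from $\Ps^1$ to $G$ are constant. Hence $M_G(U)$ embeds into the sum of the groups $\Phi_G(\Og_{x'})$, where $x'$ runs through the complement of $U_{k\sep}$. This proves (i), and shows that moving poles are critical.

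Now let $x$ be critical. By Lemma \ref{toruslem}, we may assume $T=0$, and must show that $M_G(\Ps^1_k\setminus\{x\})$ is infinite. Replace $k$ by $k\sep$ and $x$ by a point above it. Choose a coordinate $t$ with $x\neq\infty$. Let $V$ be the Henselisation of $\Og_x$ and $F:=\Frac V$. For any $N$, there are $g_1,\dots,g_N\in G(F)$ which are distinct modulo $G(V)$.

These points are defined over a finite extension of $k(t)$ inside $F$. Let $\Gamma$ be the corresponding regular proper curve and $y\in\Gamma$ the centre of $V$, so that $V$ is also the Henselisation of $\Og_{\Gamma,y}$. Let $\Sigma\subseteq\Gamma\setminus\{y\}$ be a finite set of closed points such that all $g_i$ are defined outside $\Sigma\cup\{y\}$. By weak approximation, there is a rational function $t'$ on $\Gamma$ which has a pole at each point of $\Sigma$ and satisfies $t'\equiv t\bmod\mathfrak m_y^2$.

The function $t'$ defines a finite flat morphism $\varphi\colon\Gamma\to\Ps^1_k$. By the congruence, $\varphi(y)=x$, and $\varphi$ is étale at $y$ with trivial residue field extension. So $\varphi$ induces a $k$-automorphism $\sigma$ of $V$. The traces $\mathrm{Tr}_\varphi(g_i)$ are defined on $\Ps^1_k\setminus\{x,\infty\}$, and they extend over $\infty$ by Lemma \ref{vallem}. Since the $g_i$ are defined at all points of $\varphi^{-1}(x)$ other than $y$, (F6) gives
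$$\mathrm{Tr}_\varphi(g_i)\equiv\sigma^{-1}(g_i)\pmod{G(V)}.$$
We have thus found $N$ distinct elements of $M_G(\Ps^1_k\setminus\{x\})$.
\end{proof}

\begin{corollary}\label{projcor}
If $D\subseteq Y$ is critical, then $G$ has a moving pole $x$ with $K\subseteq\kappa(x)\subseteq\kappa(D)$.
\end{corollary}
\begin{proof}
Choose an étale morphism $(t_1,\dots,t_n)$ to $\As^n_K$ near the generic point of $D$. After renumbering, $t_1,\dots,t_{n-1}$ are algebraically independent in $\kappa(D)$. The generic point of $D$ then maps to a closed point $x$ of the affine line over $K(t_1,\dots,t_{n-1})$, and $\Og_x\sh\cong\Og_{Y,D}\sh$ over $K$. Now apply Proposition \ref{lineprop}.
\end{proof}

Next we describe critical divisors in a form which survives specialisation.

\begin{lemma}\label{datumlem}
Let $D\subseteq Y$ be critical, and let $\overline G$ be a compactification of $G$. After shrinking $Y$ around the generic point of $D$, there exist\\
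(a) a smooth morphism $X\to Y$ of finite type with geometrically connected fibres and a section $e$,\\
(b) a morphism $f\colon X\setminus X_D\to G$ which vanishes along $e$, and\\
(c) an open subset $X'\subseteq X$ surjecting onto $Y$, and a morphism $\overline f\colon X'\to\overline G$ which agrees with $f$ outside $X_D$ and maps $X'_D$ into $\overline G\setminus G$.

If $V$ is a discrete valuation ring and $\Spec V\to Y$ maps the closed point, but not the generic point, into $D$, then $(X,e,f)$ pulls back to a test family which does not extend.
\end{lemma}
\begin{proof}
By (F1) and Lemma \ref{satlem}, some test family over $\Og_{Y,D}$ does not extend. Spreading it out gives (a) and (b). By (F4), $f$ is not defined at the generic point $\xi$ of the irreducible divisor $X_D$. As a map to $\overline G$, it is defined on a neighbourhood $X'$ of $\xi$. It sends $\xi$, and hence $X'_D$, into the boundary. We obtain (c) by replacing $Y$ with the open image of $X'$.

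An extension $X_V\to G$ would agree with $\overline f$ on $X'_V$, by flatness and separatedness. This is impossible, because the special fibre of $X'_V$ is non-empty and maps into the boundary.
\end{proof}

\begin{proposition}\label{descentprop}
Let $V$ be a complete discrete valuation ring which is a geometrically regular $K$-algebra, with residue field $\lambda$. If $G$ is not saturated over $V$, there is a critical divisor $D$ such that $\kappa(D)$ is purely transcendental over a finitely generated subextension of $\lambda/K$.
\end{proposition}
\begin{proof}
Let $\pi$ be a uniformiser of $V$. As $\Frac V$ is separable over $K$, (F1) and Lemma \ref{satlem} provide a test family $(X,e,f)$ which does not extend.

By (F5), $V$ is a filtered colimit of local rings of smooth $K$-schemes along local homomorphisms. The element $\pi$ and the triple $(X,e,f)$ descend to one of these rings $(A,\mathfrak m)$, with $f$ defined where $\pi\neq0$ and vanishing along $e$. We may assume that the fibres of $X$ over $A$ are geometrically connected, by keeping only the components which meet $e$ (\cite{Stacks}, Tag 055R).

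Since $\pi$ maps to a uniformiser, $\pi\in\mathfrak m\setminus\mathfrak m^2$. The ring $A':=A[\mathfrak m/\pi]$ is therefore regular, and $A'/\pi A'$ is a polynomial ring over the field $\ell:=A/\mathfrak m\subseteq\lambda$. The map $A\to V$ extends to $A'$. Let $B$ be the localisation of $A'$ at the preimage of $\pi V$. The composition
$$\Omega_K\otimes_K\lambda\to\Omega_B\otimes_B\lambda\to\Omega_V\otimes_V\lambda$$
is injective, hence so is the first map. By (F5), $B$ is geometrically regular over $K$.

Thus $B$ is a local ring of a smooth integral $K$-scheme $Y$. After shrinking $Y$, the element $\pi$ defines a prime divisor $D$, and $(X,e,f)$ is defined over $Y$. The field $\kappa(D)$ is purely transcendental over $\ell$. If $D$ were not critical, $f$ would be defined at the generic point of $X_D$ by Lemma \ref{satlem}, and hence everywhere by (F4). Pulling back to $V$ would give a contradiction.
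\end{proof}

\subsection{Rigid groups}
\begin{proposition}\label{rigidprop}
For any algebraic group $G$ over $K$, the following are equivalent, and they imply that $G$ is wound:\\
(i) $G$ is rigid,\\
(ii) $G$ has no moving pole on $\Ps^1_K$,\\
(iii) $G$ has no moving pole at all,\\
(iv) $\Hom(H,G_{K\sep})$ is finitely generated for every unirational algebraic group $H$ over $K\sep$.
\end{proposition}
\begin{proof}
If $\Ga\subseteq G$, the maps $t\mapsto ct$ for $c\in K\sep$ violate all four conditions. So let $G$ be wound. Then (i) and (ii) are equivalent by Proposition \ref{lineprop}, and (iii) trivially implies (ii).

(ii) $\Rightarrow$ (iii): Suppose $x\in\Ps^1_k$ is a moving pole. Write $k$ as the function field of a smooth $K$-scheme $Z$. The closure $D$ of $x$ in $Z\times\Ps^1$ is critical. Let $Y\subseteq Z\times\Ps^1$ be an open subset as in Lemma \ref{datumlem}. There is a closed point $z\in Z$, with $\kappa(z)$ separable over $K$, above which the fibre of $D\cap Y$ is finite and non-empty. Any point of this fibre is a critical point of $\Ps^1_{\kappa(z)}$, by Lemmata \ref{datumlem} and \ref{satlem}. Its image in $\Ps^1_K$ has the same strictly local ring, so it is a moving pole.

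For the rest of the proof we work over $k:=K\sep$. Every dense open $U\subseteq\Ps^1_k$ contains one which is defined over $K$, and shrinking $U$ enlarges $M_G(U)$. We identify $M_G(U)$ with the group of morphisms vanishing at a chosen rational point.

(i) $\Rightarrow$ (iv): Restricting a dominant rational map $\As^n\dashrightarrow H$ to the lines through a point shows that $H$ is generated by the images of pointed morphisms $U_i\to H$, with $U_i\subseteq\Ps^1_k$ open. For reasons of dimension, finitely many of them suffice. Then $\Hom(H,G)$ embeds into $\bigoplus_iM_G(U_i)$.

(iv) $\Rightarrow$ (i): Let $\Delta\neq\emptyset$ be the reduced complement of $U$. Let $H_n:=(\Res_{n\Delta/k}\Gm)/\Gm$ be the generalised Jacobian with modulus $n\Delta$, and $\iota_n\colon U\to H_n$ its pointed Abel-Jacobi map. By Rosenlicht's theorem (\cite{Se}, Chapter I, Theorems 1 and 2), any $f\in M_G(U)$ equals $h\circ\iota_n$ for some $n$ and some homomorphism $h$ defined over $\overline k$. Since $h$ maps the dense subgroup generated by $\iota_n(U(k))$ into $G(k)$, it is defined over $k$. The kernel of $H_n\to H_1$ is a successive extension of vector groups, so $h$ factors through $H_1$. Hence $M_G(U)$ is a quotient of $\Hom(H_1,G)$, and $H_1$ is unirational.
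\end{proof}

\section{Néron models over Dedekind schemes}
\subsection{Residually separable extensions}
By a \emph{model} of a finitely generated extension of $K$ we mean an integral $S$-scheme of finite type with that function field. A model of a residually separable extension has $\kappa(s)\sep$-points for infinitely many $s$, because removing finitely many closed fibres leaves a model.

\begin{lemma}\label{reslem}
(i) If $\ell$ is residually separable, so are all subextensions of $\ell/K$ and all finitely generated separable extensions of $\ell$.\\
(ii) If $S$ is of finite type over a field $k_0$, every simple finite extension $K(\theta)$ is residually separable.
\end{lemma}
\begin{proof}
(i) Every model of a subextension receives a morphism from a model of $\ell$. Every model of a separable extension has a dense open subset which is smooth and surjective over a model of $\ell$. Points with values in separably closed fields lift along such a morphism.

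(ii) Adding an element of $K$ to $\theta$, we may assume that $\theta$ is transcendental over $k_0$. It suffices to consider dense open subsets $Z\subseteq\Spec A[\theta]$, with $\Spec A\subseteq S$ open. The dominant morphism $\theta\colon Z\to\As^1_{k_0}$ misses only finitely many points. So there is a closed point $z\in Z$ such that $\theta(z)$ is algebraic over $\Fp$. If $s$ is its image in $S$, then $\kappa(z)=\kappa(s)(\theta(z))$ is separable over $\kappa(s)$.
\end{proof}

\subsection{A limit of local rings}
\begin{proposition}\label{limitprop}
Let $G$ be wound, with a model $\mathscr G$ over a dense open subset of $S$. Suppose that $\mathscr G$ is not saturated over $\Og_{S,s}$ for infinitely many $s$. Then there is a complete discrete valuation ring $V\supseteq K$, with residue field $\lambda$, such that\\
(i) every finitely generated subextension of $\lambda/K$ is residually separable,\\
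(ii) $V$ is geometrically regular over $K$, and\\
(iii) $G$ is not saturated over $V$.
\end{proposition}
\begin{proof}
We may shrink $S$ and assume that $S=\Spec A$. Spreading out the sequence $0\to T\to G\to G/T\to0$ and applying Lemma \ref{toruslem}, both over the $\Og_{S,s}$ and over $V$, we may also assume $T=0$.

Choose distinct closed points $s_1,s_2,\dots$ at which $\mathscr G$ is not saturated, and put $O_n:=\Og_{S,s_n}\sh$. Fix a non-principal ultrafilter on the positive integers, and write $\prod^\ast$ for the associated ultraproduct. Since an $A$-scheme $Z$ of finite type is covered by finitely many finitely presented affine schemes, we have
\begin{equation}\label{los}
\textstyle Z(\prod^\ast R_n)=\prod^\ast Z(R_n)
\end{equation}
for all local $A$-algebras $R_n$.

\emph{Step 1:} The ring $R:=\prod^\ast O_n$ is a Henselian valuation ring with separably closed residue field $\lambda:=\prod^\ast\kappa(s_n)\sep$. Its maximal ideal is generated by the class $\pi$ of a sequence of uniformisers. A non-zero element of $A$ is a unit in almost all $O_n$, so $K\subseteq R$. By Hensel's lemma, this inclusion extends to $K\sep$.

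The ideal $\mathfrak p:=\bigcap_m\pi^mR$ is prime, and $R/\mathfrak p$ is a discrete valuation ring. Let $V$ be its completion and $F:=\Frac V$. Any model of a finitely generated subextension of $\lambda/K$ has a $\lambda$-point, so (i) follows from \eqref{los}.

\emph{Step 2:} Let $L/K$ be finite and purely inseparable, and let $B$ be the integral closure of $A$ in $L$. As $A$ is excellent, $B$ is a finite $A$-module, so
$$\textstyle L\otimes_KR=B\otimes_AR=\prod^\ast(B\otimes_AO_n).$$
Each $B\otimes_AO_n$ is local, finite over $O_n$, and ind-étale over the Dedekind domain $B$. Hence it is a discrete valuation ring. Therefore $L\otimes_KR$ is local with principal maximal ideal, and so is its quotient $L\otimes_KV/\pi^2V$. Now $L\otimes_KV$ is a one-dimensional Noetherian local ring, and $\pi^2$ lies in the square of its maximal ideal. So it is regular, which proves (ii).

\emph{Step 3:} The residue field of $R_{\mathfrak p}$ is contained in $F$, so it is separable over $K$ by (ii). Lemma \ref{vallem} and \eqref{los} give
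$$\textstyle G(R_{\mathfrak p})/G(R)=G(\Frac R)/G(R)=\prod^\ast\Phi_{\mathscr G}(O_n).$$
This is an ultraproduct of infinite groups, and hence uncountable.

We claim that reduction modulo $\mathfrak p$ embeds it into $G(F)/G(V)=\Phi_G(V)$. Let $g\in G(R_{\mathfrak p})$ have its reduction in $G(V)$. Extend $g$ to a morphism from $\Spec R$ to a compactification of $G$. The pull-back of this morphism to $\Spec V$ lands in $G$. So the closed point of $\Spec R$ is mapped into $G$, and $g\in G(R)$. This proves the claim, and (iii) follows.
\end{proof}

\subsection{The existence criterion}
\begin{theorem}[Theorem \ref{B}]\label{mainthm}
Let $S$ be an excellent Dedekind scheme with function field $K$. An algebraic group $G$ over $K$ admits a Néron lft-model over $S$ if and only if it is wound and has no moving pole $x$ with $\kappa(x)$ residually separable over $S$.
\end{theorem}
\begin{proof}
By (F1), we may assume that $G$ is wound. Fix a model $\mathscr G$ over a dense open subset of $S$. By (F2) and Lemma \ref{satlem}, a Néron lft-model fails to exist exactly if $\mathscr G$ is not saturated at infinitely many closed points.

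Suppose this is the case. Apply Proposition \ref{descentprop} to the ring $V$ of Proposition \ref{limitprop}. We obtain a critical divisor $D$, and $\kappa(D)$ is residually separable by Lemma \ref{reslem}(i). Corollary \ref{projcor} gives a moving pole $x$ with $\kappa(x)\subseteq\kappa(D)$. Its residue field is residually separable, by the same lemma.

Conversely, let $x$ be a moving pole with $\kappa(x)$ residually separable. By Proposition \ref{lineprop}, there is a critical divisor $D\subseteq Y$ with $\kappa(D)=\kappa(x)$. Choose data (a), (b), (c) as in Lemma \ref{datumlem}, and shrink $Y$ so that it is étale over $\As^n_K$. After shrinking $S$, everything spreads out: we get an étale $\As^n_S$-scheme $\mathscr Y$, an integral divisor $\mathscr D\subseteq\mathscr Y$, and data with properties (a), (b), (c) relative to $\mathscr G$ and a compactification of it.

For infinitely many $s$, the scheme $\mathscr D$ has a $\kappa(s)\sep$-point. Put $V:=\Og_{S,s}\sh$. The lifts of this point to $\mathscr Y(V)$ correspond bijectively to a residue class in $\As^n(V)$. Such a class is Zariski dense in the generic fibre, whereas the image of $D$ is not. Hence some lift has its generic point outside $\mathscr D$. By the last paragraph of the proof of Lemma \ref{datumlem}, pulling back along this lift gives a test family for $\mathscr G_V$ which does not extend. So $\mathscr G$ is not saturated at any of these points $s$.
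\end{proof}

\begin{theorem}[Theorem \ref{A}]\label{curvethm}
If $G$ satisfies the equivalent conditions of Proposition \ref{rigidprop}, it admits a Néron lft-model over $S$. The converse holds if $S$ is of finite type over a field.
\end{theorem}
\begin{proof}
A rigid group is wound and has no moving poles, so Theorem \ref{mainthm} applies. A group which is not rigid has a moving pole $x\in\Ps^1_K$. The extension $\kappa(x)/K$ is finite and simple, so the converse follows from Lemma \ref{reslem}(ii) and Theorem \ref{mainthm}.
\end{proof}

\begin{corollary}
Let $S$ be of finite type over a field. The class of algebraic groups admitting a Néron lft-model over $S$ is closed under extensions. Moreover, $G$ belongs to it if and only if its maximal unirational subgroup does.
\end{corollary}
\begin{proof}
The functor $\Hom(H,-)$ is left exact, and the maximal unirational subgroup commutes with separable field extensions (\cite{BLR}, Chapter 10.3, Remark 4).
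\end{proof}

\noindent\textbf{Remark.} Let $G_0$ be a wound group over a field $k_0$ which is not rigid, such as the Jacobian from Theorem \ref{D}. Then $(G_0)_{k_0(t)}$ is not rigid, so it has no Néron lft-model over $\As^1_{k_0}$. Let $S$ be obtained from $\As^1_{k_0}$ by inverting all polynomials without a zero in $k_0$. It has infinitely many closed points, all with residue field $k_0$. By Lemmata \ref{toruslem} and \ref{vallem}, applied over $k_0$, the constant model is saturated at all of them. So the same group does have a Néron lft-model over $S$. This is why Theorem \ref{mainthm} has to refer to $S$.

\section{Néron models of Picard schemes}
\subsection{Seminormal schemes}
The following argument is in the spirit of Weibel's computation \cite{We} of $\Pic(X\times\Gm)$.

\begin{theorem}[Theorem \ref{C}]\label{picthm}
Let $X$ be a proper seminormal $K$-scheme, each connected component of which has a $K\sep$-point. Then every smooth connected subgroup $G\subseteq\Pic_{X/K}$ is rigid, and hence admits a Néron lft-model over $S$.
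\end{theorem}
\begin{proof}
Seminormality is preserved by separable algebraic field extensions and ascends along smooth morphisms (\cite{GT}, Section 5). So we may assume that $K=K\sep$ and that $X$ is connected with a rational point.

Let $U\subseteq\As^1_K$ be dense and open, let $o\in U(K)$, and put $Y:=X\times U$. As $X$ has a rational point, $\Pic_{X/K}(U)=\Pic Y$. It suffices to show that the kernel $N$ of the restriction $o^\ast\colon\Pic Y\to\Pic X$ is finitely generated.

By normalisation and Noetherian induction, there is a finite morphism $X_0\to X$, with $X_0$ normal, such that every point of $X$ has a preimage with the same residue field. Put $X_1:=(X_0\times_XX_0)_{\mathrm{red}}$ and $Y_i:=X_i\times U$. We claim that, omitting direct images,
\begin{equation}\label{equaliser}
\Og_Y=\ker(\Og_{Y_0}\rightrightarrows\Og_{Y_1}).
\end{equation}
Let $Y'$ be the relative spectrum of the right hand side. It is reduced and finite over $Y$, and $Y_0\to Y'$ is surjective. Two geometric points of $Y'$ with the same image in $Y$ lift to a geometric point of $Y_1$, so they coincide. Hence $Y'\to Y$ is a universal homeomorphism. Its residue field extensions are trivial by the choice of $X_0$. Since $Y$ is seminormal, $Y'=Y$, as claimed.

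On each component of the normal scheme $Y_0$, every Weil divisor class comes from $X_0$, because open subsets of an affine line have trivial class group. Hence every $\mathscr L\in N$ becomes trivial on $Y_0$. Let $\widetilde N$ be the group of isomorphism classes of triples $(\mathscr L,\alpha,\beta)$, where $\mathscr L$ is a line bundle on $Y$, $\alpha$ trivialises it on $X\times\{o\}$, and $\beta$ trivialises it on $Y_0$ compatibly with $\alpha$. Rescaling $\beta$ by a unit on $X_0$ shows that $\widetilde N\to N$ is surjective.

The ratio of the two pull-backs of $\beta$ to $Y_1$ defines a homomorphism from $\widetilde N$ to the group $\Lambda$ of units on $Y_1$ which equal $1$ on $X_1\times\{o\}$. By \eqref{equaliser}, its kernel maps to zero in $N$. Finally, $\Lambda$ embeds into the product of the lattices $\Og(U_{\kappa(\eta)})^\times/\kappa(\eta)^\times$ over the generic points $\eta$ of $X_1$. Thus $N$ is finitely generated.
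\end{proof}

\subsection{Some results on Brauer groups}
From now on, put $K_0:=\Fp(a,b)$ and $k:=K_0\sep$. Let $C$ be a regular proper curve over $k$ with $\Gamma(C,\Og_C)=k$. Write $E$ for its function field and $J$ for its Jacobian, which is smooth because $H^2(C,\Og_C)=0$. If $C$ has no rational point, the Brauer group can contribute rational curves on $J$:

\begin{lemma}\label{leraylem}
For a dense open $U\subseteq\As^1_k=\Spec k[t]$, we have
$$M_J(U)\cong\ker(\Br U\to\Br(C\times U))=\ker(\Br U\to\Br E(t)).$$
\end{lemma}
\begin{proof}
The Leray spectral sequence gives an exact sequence
$$0\to\Pic(C\times U)\to\Pic_{C/k}(U)\to\Br U\to\Br(C\times U).$$
As $C$ is regular and $\Br k=0$, we have $\Pic(C\times U)=\Pic C=\Pic_{C/k}(k)$. Moreover, $\Pic_{C/k}(U)/\Pic_{C/k}(k)=M_J(U)$. The second equality holds because $C\times U$ is regular and integral.
\end{proof}

Let $\Car$ be the Cartier operator on closed $1$-forms. It is additive, its kernel consists of the exact forms, and it satisfies
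$$\Car(y^p\omega)=y\,\Car\omega,\qquad\Car(z^{p-1}dz)=dz.$$
Its inverse $\Car^{-1}$ is defined modulo exact forms. Let $R$ be a localisation of $k[t]$ or $E[t]$. The Kummer sequence and the logarithmic Cartier sequence give a functorial isomorphism
$$\Omega_R/\bigl(dR+(\Car^{-1}-1)\Omega_R\bigr)\xrightarrow{\ \sim\ }\Br(R)[p],\qquad\omega\mapsto\{\omega\}.$$
Over a field, $\{g\,da/a\}$ is, up to sign, the class of the cyclic algebra $[g,a)$. See \cite{Ill}, Chapter 0, Section 2 and \cite{GS}, Section 9.2 for these facts. In particular, $\{\omega\}=\{\Car\omega\}$ for closed $\omega$. We call $\omega$ \emph{nilpotent} if $\Car^N\omega$ is defined and zero for some $N$.

\begin{lemma}\label{injlem}
Suppose that $\Omega_k\to\Omega_E$ is injective, and that every form in $\Omega_k$ which becomes nilpotent over $E$ is closed over $k$. Then $J$ is wound.
\end{lemma}
\begin{proof}
Injectivity implies $k\cap E^p=k^p$. Applying the second hypothesis to $\omega,\Car\omega,\dots$ in turn, we see that a form which becomes nilpotent over $E$ is already nilpotent over $k$.

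A copy of $\Ga$ in $J$ would give an element of order $p$ in $M_J(\As^1)$. By Lemma \ref{leraylem}, it therefore suffices to show that a class $\{\omega\}\in\Br(k[t])[p]$ which vanishes over $E[t]$ is zero. Write
\begin{equation}\label{relation}
\omega=\Car^{-1}\eta-\eta+d\phi,\qquad\eta\in\Omega_{E[t]},\quad\phi=\textstyle\sum\phi_mt^m\in E[t],
\end{equation}
and expand
$$\omega=\omega_0+\sum_{m\geq1}t^m(\omega_m+e_m\,dt/t),\qquad\eta=\eta_0+\sum_{m\geq1}t^m(\eta_m+\epsilon_m\,dt/t).$$
We may omit $\omega_0$, because $\Br k=0$. The coefficients of $t^{pm}dt/t$ in \eqref{relation} give $e_{pm}=\epsilon_m^p-\epsilon_{pm}$. By descending induction, all $\epsilon_m$ lie in $k$. Subtracting $(\Car^{-1}-1)\sum\epsilon_mt^mdt/t$ from $\omega$ removes the $e_{pm}$, and subtracting an exact form removes the other $e_m$. Next we apply $\Car^{-1}$ repeatedly to the individual terms. Without changing its class, we thereby bring $\omega$ into the form
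$$\omega=\sum_{p\nmid m}t^{mp^N}\zeta_m,\qquad\zeta_m\in\Omega_k,\quad N\geq1.$$

Write down \eqref{relation} afresh for this $\omega$. The terms in $dt/t$ now show that all $\epsilon_m$ vanish, and that $\phi_m=0$ for $p\nmid m$. Fix such an $m$. The remaining terms give $\eta_m=0$ and
$$\delta_{jN}\,\zeta_m\equiv\Car^{-1}\eta_{mp^{j-1}}-\eta_{mp^j}\pmod{dE}\qquad(j\geq1).$$
Since $\Car^{-1}$ is injective, descending induction gives $\eta_{mp^j}=0$ for $j\geq N$. The congruences for $j=N,\dots,1$ then say that $\Car^N\zeta_m=\eta_m=0$ over $E$. Hence $\Car^N\zeta_m=0$ over $k$, and $\{t^{mp^N}\zeta_m\}=\{t^m\Car^N\zeta_m\}=0$.
\end{proof}

\begin{lemma}\label{nonsplitlem}
Let $F:=k(t)$, and let $w\in F^p(a)$ have a pole of order at least $2$ at the closed point $t^p=a$. Then $\{wb\,da\}\neq0$ in $\Br F$.
\end{lemma}
\begin{proof}
The algebra $[wab,a)$ has generators $\alpha,\delta$ with $\alpha^p=a$, $\delta^p-\delta=wab$ and $\delta\alpha-\alpha\delta=\alpha$. If it is split, it has a module which is a line over $F(\alpha)$. On this line, $\delta$ acts as $\alpha\partial_\alpha+y$ for some $y=\sum_{l<p}y_l\alpha^l$ with $y_l\in F$. Jacobson's formula gives
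$$wab=y^p+(\alpha\partial_\alpha)^{p-1}y-y=Y-y_0,\qquad Y:=\textstyle\sum_{l<p}y_l^pa^l.$$

Let $\partial_a,\partial_b$ be the partial derivatives for the $p$-basis $a,b,t$ of $F$. Both preserve the local ring at $t^p=a$, and $\partial_b$ kills its uniformiser. So $\partial_a$ raises pole orders by at most one, and $\partial_b$ does not raise them.

Since $wa=-\partial_by_0$, the pole order $m$ of $y_0$ is at least that of $w$. In particular, $m\geq2$, and $Y$ has pole order at most $m$. But $y_0^p=Y-(a\partial_a)^{p-1}Y$, so $pm\leq m+p-1$. This contradicts $m\geq 2$.
\end{proof}

\subsection{Construction of a regular curve}
Put $q:=p^3$, $I:=\{1,\dots,p^2\}$ and $I':=\{p^2+1,\dots,q-1\}$. Let $(c_i)_{i\in I}$ enumerate the monomials $a^lb^m$ with $0\leq l,m<p$, starting with $c_1=1$. They form a basis of $k$ over $k^p$.

We shall choose polynomials $x_i\in K_0[u]$ for $i\in I'$, and $s_{ij}\in K_0[u]$ for $i\in I$ and $0\leq j\leq p-2$. We then set
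\begin{equation}\label{xdef}
x_i:=c_iu-\delta_{i1}a^{p-1}u^p+\sum_{j=0}^{p-2}a^js_{ij}^p\qquad(i\in I).
\end{equation}
A prime on a polynomial denotes $d/du$, so $x_i'=c_i$ for $i\in I$. Let $\mathbf v$ be the tuple consisting of $x_1,\dots,x_{q-1}$, the $x_i'$ for $i\in I'$, and all $s_{ij}'$.

\begin{lemma}\label{genericlem}
The choices can be made so that no non-zero polynomial over $\overline k$ of degree at most $q$ vanishes on $\mathbf v$.
\end{lemma}
\begin{proof}
Let $N$ be the dimension of the space of such polynomials, and take distinct $u_1,\dots,u_N\in K_0$. By interpolation, the values and first derivatives of the chosen polynomials at the $u_\nu$ can be prescribed freely in $K_0$. For each $\nu$, the possible tuples $\mathbf v(u_\nu)$ form a product of infinite sets, which is Zariski dense. We can therefore choose $\mathbf v(u_1),\dots,\mathbf v(u_N)$ successively so that they impose independent linear conditions.
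\end{proof}

Fix such a choice. Let $C_0$ be the regular proper curve over $K_0$ with function field $K_0(u)(x_0)$, where $x_0$ is defined by
\begin{equation}\label{curve}
b=x_0^q+x_1^qa+\dots+x_{q-1}^qa^{q-1}.
\end{equation}
This equation is irreducible over $k(u)$, since $b\notin k(u)^p(a)$. So $C:=(C_0)_k$ is a regular integral curve, whose function field $E$ has basis $1,x_0,\dots,x_0^{q-1}$ over $k(u)$. Lemma \ref{genericlem} thus implies:
\begin{itemize}
\item[$(\ast)$] No non-zero polynomial over $k$, of total degree at most $q$ and of degree less than $q$ in the first variable, vanishes on $(x_0,\mathbf v)$.
\end{itemize}

The space $\Omega_E$ has basis $da,du,dx_0$, and $db=(\sum_{i\geq1}ix_i^qa^{i-1})\,da$. The coefficient does not lie in $k$, because its $q$-th root $\sum_{i\geq1}ia^{(i-1)/q}x_i\in\overline k[u]$ is not constant, by Lemma \ref{genericlem}. Hence $\Omega_k\to\Omega_E$ is injective. In particular, $k$ is algebraically closed in $E$, so $\Gamma(C,\Og_C)=k$ and the previous subsection applies. We denote by $\partial_0,\partial_u$ the $k$-derivations of $E$ dual to $dx_0,du$. If $y\,da\in\Omega_E$ is closed, then $\partial_0y=\partial_uy=0$.

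We need a formula for $\Car^3$ on the image of $\Omega_k$. Let $A,B,X_0,\dots,X_{q-1}$ be variables, and put $\Xi:=\sum X_iA^i$. For $f=\sum_{l,m<q}f_{lm}^qa^lb^m\in k$, put $\widetilde f:=\sum f_{lm}A^lB^m$. Let $\rho\colon k[X][A]\to k[X]$ be the $k[X]$-linear map which sends $A^{lq+q-1}$ to $a^l$ and all other powers of $A$ to $0$. For $y\in E$, we have
$$\Car^3(y^qa^m\,da)=y\,\rho(A^m)\,da.$$
Let $\omega=f\,da+g\,db\in\Omega_k$. Substituting \eqref{curve}, we find that $\Car^3\omega$ is defined over $E$, and that
\begin{equation}\label{hdef}
\Car^3\omega=h(x)\,da,\qquad h:=\rho\bigl(\widetilde f(A,\Xi)+\widetilde g(A,\Xi)\,\partial_A\Xi\bigr)\in k[X].
\end{equation}
For example,
\begin{equation}\label{xi}
\Car^3(a^{q-1-i}b\,da)=x_i\,da.
\end{equation}
Write $d\omega=w\,db\wedge da$ over $k$, so that $\widetilde w=\partial_B\widetilde f-\partial_A\widetilde g$. The map $\rho$ kills all derivatives with respect to $A$, in particular that of $\widetilde g(A,\Xi)A^i$. Differentiating \eqref{hdef} therefore gives
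\begin{equation}\label{hi}
h_i:=\partial h/\partial X_i=\rho\bigl(\widetilde w(A,\Xi)A^i\bigr).
\end{equation}
Note that these polynomials have degree less than $q$.

\begin{proposition}\label{woundprop}
The Jacobian $J$ of $C$ is wound.
\end{proposition}
\begin{proof}
Let $\omega\in\Omega_k$ become nilpotent over $E$, and keep the notation above. By Lemma \ref{injlem}, it suffices to show that $w=0$.

\emph{Step 1:} The form $\Car^3\omega=h(x)\,da$ is closed. Applying $\partial_0$ and $\partial_u$ to $h(x)$ gives
$$h_0(x)=0,\qquad\sum_{i\in I}c_ih_i(x)+\sum_{i\in I'}x_i'h_i(x)=0.$$
By $(\ast)$, we have $h_i=0$ for $i\in\{0\}\cup I'$ and $\sum_{i\in I}c_ih_i=0$, as polynomials.

Write $\widetilde w=\sum_{m<q}w_m(A)B^m$. Taking homogeneous components in \eqref{hi}, we get $\rho(w_m\Xi^mA^i)=0$ for all $m$ and all $i\in\{0\}\cup I'$. Specialising $\Xi$ to $A^l$ yields $\rho(w_mA^{lm+i})=0$ for $0\leq l<q$.

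If $0<m<p^3$, the numbers $lm$ cover all multiples of $p^2$ modulo $q$. The set $\{0\}\cup I'$ meets every residue class modulo $p^2$. So the exponents $lm+i$ cover all classes modulo $q$. Since $\rho(A^qP)=a\rho(P)$ for all $P$, it follows that $w_m=0$.

For $m=0$, the same equations show that $w_0=\sum_{i\in I}\lambda_iA^{q-1-i}$ with $\lambda_i\in k$. Then $h_i=\lambda_i$ for $i\in I$, so
\begin{equation}\label{lambda}
w=\sum_{i\in I}\lambda_i^qa^{q-1-i},\qquad\sum_{i\in I}c_i\lambda_i=0.
\end{equation}

\emph{Step 2:} By \eqref{lambda}, the form $\omega-wb\,da$ is closed over $k$. Let $\omega^\ast\in\Omega_k$ be its image under $\Car$, and let $h^\ast$ be the polynomial attached to $\omega^\ast$ by \eqref{hdef}. By \eqref{xi}, \eqref{xdef} and \eqref{lambda},
$$\Car^3(wb\,da)=\sum_{i\in I}\lambda_ix_i\,da=\Bigl(\sum_{i\in I}\sum_{j\leq p-2}\lambda_ia^js_{ij}^p-\lambda_1a^{p-1}u^p\Bigr)da.$$
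For $0\leq j<p$, define $\mu_{ij}\in E$ by $\Car(\lambda_ia^j\,da)=\mu_{ij}\,da$. Expand $\lambda_i$ in the basis $a^lb^m$ of $k$ over $k^p$ and substitute \eqref{curve}. This shows that $\mu_{ij}$ is a polynomial over $k$ of degree less than $p$ in $x_0^{q/p},\dots,x_{q-1}^{q/p}$. In particular, $\partial_u\mu_{ij}=0$. Now
$$\Car^4\omega=\Bigl(\sum_{i\in I}\sum_{j\leq p-2}\mu_{ij}s_{ij}-\mu_{1,p-1}u+h^\ast(x)\Bigr)da$$
is closed as well. Applying $\partial_u$ gives
$$\sum_{i\in I}\sum_{j\leq p-2}\mu_{ij}s_{ij}'-\mu_{1,p-1}+\sum_{i\in I}c_ih_i^\ast(x)+\sum_{i\in I'}x_i'h_i^\ast(x)=0.$$
By $(\ast)$, the coefficients $\mu_{ij}$ of the $s_{ij}'$ vanish.

\emph{Step 3:} As $k\subseteq E^p(a)$, we can write $\lambda_i=\sum_{l<p}y_{il}^pa^l$ with $y_{il}\in E$. Then $\mu_{ij}=y_{i,p-1-j}$. By Step 2, $\lambda_i=y_{i0}^p\in E^p\cap k=k^p$. The $c_i$ are linearly independent over $k^p$, so \eqref{lambda} forces all $\lambda_i$ to vanish. Hence $w=0$.
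\end{proof}

\begin{proposition}\label{movingprop}
Put $\pi:=t^p-a$ and $U:=\Spec k[t,1/\pi]$. Then $M_J(U)$ is not finitely generated.
\end{proposition}
\begin{proof}
Let $Z$ be the $\Fp$-vector space of tuples $z=(z_i)_{i\in I}$ in $k(t)$ such that each $\pi z_i$ is a polynomial of degree less than $p$, and
\begin{equation}\label{nu}
z_1=\sum_{i\in I}c_iz_i^p.
\end{equation}
This is the equation of the group of logarithmic $2$-forms used in \cite{OS}. For $z\in Z$, put
$$w(z):=\sum_{i\in I}z_i^{pq}a^{q-1-i},\qquad\theta(z):=\{w(z)\,b\,da\}\in\Br U.$$
The map $\theta$ is additive. By Lemma \ref{leraylem}, it suffices to show that $Z$ is infinite, that $\theta$ is injective, and that its image vanishes in $\Br E(t)$.

\emph{Step 1:} Put $\phi_0:=a/\pi$ and $\phi_l:=t^{p-l}/\pi$ for $0<l<p$. The identity $a\pi^{p-1}=\sum_{l=1}^pa^lt^{p(p-l)}$ shows that $\phi_0=\sum_{l<p}a^l\phi_l^p$. For $e\in k$, define $\psi_0,\dots,\psi_{p-1}\in k$ in the same way, with $(e,b)$ in place of $(t,a)$. Setting $z_i:=\phi_l\psi_m$ for $c_i=a^lb^m$, we obtain an element of $Z$ with $z_1=ab/(\pi(e^p-b))$. As $e$ varies, this gives infinitely many elements.

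\emph{Step 2:} Let $z\neq0$. Then $w(z)\neq0$, since $1,a,\dots,a^{q-1}$ are linearly independent over $k(t)^q$. The function $w(z)$ vanishes to order at least $pq$ at infinity. Its only possible pole is the point $\pi=0$, which has degree $p$. So it has a pole of order at least $q$ there, and $\theta(z)\neq0$ by Lemma \ref{nonsplitlem}.

\emph{Step 3:} Over $E(t)$, formula \eqref{xi} gives $\Car^3(w(z)b\,da)=\sum_{i\in I}z_i^px_i\,da$. Forms $y^pa^j\,da$ with $0\leq j\leq p-2$ are exact. Hence, by \eqref{xdef} and \eqref{nu},
$$\sum_{i\in I}z_i^px_i\,da\equiv z_1u\,da-(z_1u)^pa^{p-1}\,da\equiv(1-\Car^{-1})(z_1u\,da)$$
modulo exact forms. So $\theta(z)$ vanishes in $\Br E(t)$.
\end{proof}

\begin{theorem}[Theorem \ref{D}]\label{counterthm}
Over every field $K$ with $[K:K^p]>p$, there is a regular proper curve with field of constants $K$ whose Jacobian is wound but not rigid. If $S$ is of finite type over an imperfect field, its function field satisfies this hypothesis, and the Jacobian has no Néron lft-model over $S$.
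\end{theorem}
\begin{proof}
Two $p$-independent elements $a,b\in K$ make $K$ a separable extension of $K_0$. Hence $(C_0)_K$ is regular, with field of constants $K$. Its Jacobian is wound by Proposition \ref{woundprop}. It is not rigid by Proposition \ref{movingprop}, since extending the ground field can only enlarge $M_J(U)$.

If $S$ is of finite type over $k_0$, then $[K:K^p]=p\,[k_0:k_0^p]$. The last assertion therefore follows from Theorem \ref{curvethm}.
\end{proof}

\noindent\textbf{Remark.} By Proposition \ref{rigidprop}, this Jacobian contains a non-zero unirational subgroup. So the first part of Question 1 in \cite{Ov1}, Section 4.4 also has a negative answer.

\subsection{Some open questions}
Our proof uses the commutativity of $G$ in an essential way, most visibly through the trace in Proposition \ref{lineprop}. Moreover, the criterion does not by itself give a list of the rigid unirational groups. We leave the following open.

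\medskip\noindent\textbf{Question 1.} \emph{Do rational curves also detect the existence of Néron lft-models for non-commutative wound unipotent groups?}

\medskip\noindent\textbf{Question 2.} \emph{Is there a structure theory of rigid unirational groups when $[K:K^p]>p$, comparable to the classification up to relative perfection obtained in \cite{OS} when $[K:K^p]=p$?}

\end{document}
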